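\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\F}{{\bf F}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\eop}{\hfill$\square$}

\begin{document}
\title{Area-Minimizing Solutions to Special Lagrangian Equations
with Discontinuous Gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em Abstract.} In every dimension $n\ge 6$ we construct a Lipschitz
solution of the Special Lagrangian Equation which is not $C^1$, although
its gradient graph is a calibrated, area-minimizing current without
boundary. It lies in $W^{2,p}$ for all $p<5$, and it is not a uniform
limit of classical solutions.

\section{Introduction}

This paper is concerned with the equation
\begin{equation}\label{sle}
\F(D^2u):=\arctan\lambda_1+\dots+\arctan\lambda_n=\theta
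\end{equation}
in a ball $B\subset\R^n$. Here $\lambda_1\le\dots\le\lambda_n$ are the
eigenvalues of $D^2u$, and the phase $\theta$ is a constant. The equation
comes from geometry: the gradient graph $\{x+iDu(x)\}\subset\C^n$ of a
smooth solution is calibrated, and therefore minimizes area [HL1].

For any $|\theta|<n\pi/2$ and any continuous boundary data the Dirichlet
problem for (\ref{sle}) has a unique continuous viscosity (or
Harvey--Lawson) solution [HL2]. It is analytic if $|\theta|\ge(n-2)\pi/2$,
see [WY2]. For the other phases the equation is not convex, and
Nadirashvili and Vl\u adu\c t [NV] found solutions in $\R^3$ which are
exactly $C^{1,1/3}$. They conjectured that solutions with smooth boundary
data are always $C^1$. Wang and Yuan [WY1] then found singular solutions of
class $C^{1,1/(2m-1)}$ for all $m\ge2$. Bhattacharya, Orriols and
Skorobogatova [BOS] recently found one of class $C^{1,1}$ in $\R^5$. All
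these solutions are $C^1$ and have area-minimizing gradient graphs.

Mooney and Savin [MS] disproved the conjecture, and Mooney and Shankar
[MSh] extended their example to all non-convex phases. In these solutions
the gradient jumps across a hypersurface. The graph has to be completed by a
vertical piece, and the completed graph is not minimal. In the positive
direction, Fan [F] proved that a semi-convex $W^{2,1}$ solution in $\R^3$
has a smooth area-minimizing gradient graph, obtained related results in
higher dimensions, and proposed $C^1$ as the natural condition for
minimality.

Thus, in all examples known to us, the gradient is discontinuous only when
the viscosity solution no longer describes a special Lagrangian variety.
This leaves open the geometric form of the $C^1$ problem: {\em is a solution
with an area-minimizing gradient graph continuously differentiable in the
interior?} We show that the answer is {\em no}.

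Namely, for $n=6$ and $\theta=0$, and also for $n\ge7$ and
$|\theta|<(n-6)\pi/2$, we construct a Lipschitz viscosity solution $u$ of
(\ref{sle}) in a ball such that:

\smallskip
$(i)$ $u$ is analytic outside an affine subspace $\Sigma$ of codimension
five, and $u\in W^{2,p}$ for all $p<5$;

\smallskip
$(ii)$ $u$ is not differentiable at any point of $\Sigma$;

\smallskip
$(iii)$ the graph of $Du$, with nothing added to it, is an area-minimizing
current without boundary;

\smallskip
$(iv)$ $u$ is not a uniform limit of classical solutions, or even of
classical subsolutions, near any point of $\Sigma$.

\smallskip
Unlike the earlier examples, $u$ is neither semi-convex nor semi-concave. To
our knowledge it is also the first solution of class $W^{2,1}$ which is not
$C^1$.

We write $\R^6=\R^5\times\R$, where $\R^5$ is the space of traceless
symmetric $3\times3$ matrices with its action of $SO(3)$, as in [NTV] and
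[BOS]. The gradient graph will be a special Lagrangian cone which crosses
the subspace $\Sigma\times\R^6$ along a smooth hypersurface of the cone. The
limit values of $Du$ at a point of $\Sigma$ then form a compact hypersurface
of $\R^5$, and the equation forces it to be saddle. It must therefore have
singularities. We place them on a Veronese surface and model the graph there
on the Harvey--Lawson torus cone in $\C^3$. The main observation is that
this cone, cut along its real points, is itself a gradient graph over a
conical region. The sixth variable is used to tilt the cone, so that this
region becomes narrow enough to fit.

The analytic tools are of a familiar kind. The perturbation of a cone goes
back to Caffarelli, Hardt and Simon [CHS], and the solution of the equation
along a thin set is in the spirit of Smale's bridge principle [S]; for their
special Lagrangian versions see [J], [DG]. The proof of $(iv)$ is a Morse
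theory argument of Andreotti--Frankel type; a comparable failure of
smoothing for $q$-convex functions was found in [DF].

Our result concerns interior regularity: $\Sigma$ reaches $\partial B$, so
the boundary values of $u$ are only Lipschitz. We do not know whether such
solutions exist for $3\le n\le5$. Because of $(iv)$, the example also leaves
open the following question.

\smallskip
{\bf Question.} {\em Is every uniform limit of classical solutions of
$(\ref{sle})$ of class $C^1$?}

\section{Calibrations and Lagrangian Deformations}

This section collects the general facts that we need. A continuous function
$u$ is a {\em viscosity solution} of (\ref{sle}) if
$\F(D^2\psi(x))\ge\theta$ (resp.\ $\le\theta$) whenever a $C^2$ function
$\psi$ touches $u$ from above (resp.\ below) at $x$.

On the gradient graph of a smooth solution the form
$e^{-i\theta}dz_1\wedge\dots\wedge dz_n$ is the volume form. Its real part
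is closed and has comass one [HL1]. Hence an integral current whose oriented
tangent planes are almost everywhere those of such a graph is
{\em calibrated}: each compact piece of it has the least mass among all
integral currents with the same boundary.

\medskip
We use the following model of $\C^6$. Let $E=Sym^2(\R^3)$ with the scalar
product $Tr(AB)$, let $V\subset E$ be the subspace of traceless matrices,
and let $G=SO(3)$ act by conjugation. Put
$$e_0=\frac{\diag(1,1,1)}{\sqrt3},\quad e_1=\frac{\diag(-1,-1,2)}{\sqrt6},
\quad e_2=\frac{\diag(1,-1,0)}{\sqrt2}.$$
For $j<k$ let $e_{jk}$ have the entries $1/\sqrt2$ at $(j,k)$ and $(k,j)$,
and zeros elsewhere. These six matrices form an orthonormal basis of $E$. We
write a point of $E\otimes\C=\C^6$ as
\begin{equation}\label{coord}
z=Z+\zeta e_0,\qquad Z=P+iX,\quad\zeta=y-iq,\qquad X,P\in V,\quad y,q\in\R .
\end{equation}
The $e_1$- and $e_2$-components of $Z$ are denoted by $Z_1,Z_2$, and
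likewise for $X$. Let $\Omega=dZ\wedge d\zeta$ be the holomorphic volume
form and let $\tau$ be complex conjugation.

The {\em angle} $\Theta(\iota)\in\R/\pi\Z$ of a Lagrangian immersion
$\iota:M\to\C^6$ is defined by $\iota^*\Omega=\pm ie^{i\Theta}{\rm vol}$.
When it is small we regard it as a real number. We call $\iota$
{\em special} if $\Theta(\iota)=0$. The graph $\{(P,q)=Du(X,y)\}$ is
Lagrangian, and on it
\begin{equation}\label{omega}
\Omega=i\;\overline{\det(I+iD^2u)}\;dX\wedge dy .
\end{equation}
So this graph is special exactly when $\F(D^2u)\in\pi\Z$.

Let $A(U_1,U_2,U_3)=\langle D_{U_1}U_2,iU_3\rangle$ be the second
fundamental form of a Lagrangian immersion $\iota$. It is a symmetric
tensor. If $f$ is a function on $M$ and $|A||df|$ is small, the equation
\begin{equation}\label{xi}
\langle\xi,\cdot\rangle-\tfrac12A(\xi,\xi,\cdot)=df
\end{equation}
determines a unique small tangent field $\xi=\nabla f+O(|A||df|^2)$. We put
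$\iota[f]:=\iota+i\xi$. This is an explicit form of the Lagrangian
neighbourhood theorem.

\medskip
{\bf Lemma 2.1.} {\em An immersion $\iota+i\xi$, with $\xi$ tangent, is
Lagrangian if and only if the left side of $(\ref{xi})$ is a closed form.
Moreover,
\begin{equation}\label{lin}
\Theta(\iota[f])=\Theta(\iota)+\Delta f+Q(f),
\end{equation}
where $\Delta$ is the Laplacian of the induced metric and $Q(f)$ is a smooth
function of $(df,\nabla^2f)$ and of $A,\nabla A$ which vanishes to second
order at $(df,\nabla^2f)=0$.}

\smallskip
{\em Proof.} The symplectic form $\langle i\,\cdot,\cdot\rangle$ takes on
the pair $U+iD_U\xi$, $W+iD_W\xi$ the value
$$\langle U,D_W\xi\rangle-\langle D_U\xi,W\rangle
+\langle iD_U\xi,D_W\xi\rangle .$$
This is the differential of
$-\langle\xi,\cdot\rangle+\frac12\langle i\xi,D\xi\rangle$, and
$\langle i\xi,D\xi\rangle=A(\xi,\xi,\cdot)$. An orthonormal tangent frame is
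a unitary frame of $\C^6$. In it the differential of $\iota+i\xi$ has the
matrix $I-A(\xi,\cdot,\cdot)+i\nabla\xi$. The angle changes by the argument
of the determinant of this matrix, which gives (\ref{lin}). \eop

\medskip
By a {\em symmetric cone} we mean a Lagrangian immersion which is
equivariant with respect to $G$, to $\tau$ and to the dilations. A function
on it is {\em admissible of degree $d$} if it is $G$-invariant, odd under
$\tau$ and homogeneous of degree $d$. The angle of a symmetric cone is
admissible of degree $0$, since $\tau^*\Omega=\overline\Omega$. If $f$ is
admissible of degree $2$, then $\iota[f]$ is again a symmetric cone. Indeed,
(\ref{xi}) is invariant under $G$ and under dilations, while $\tau$ changes
the signs of $A$ and $df$, hence of $\xi$, and also the sign of $i$.

\medskip
Finally we recall the linear theory on a cone $\cC$ over a closed Riemannian
surface. Let $r$ be the distance to the vertex, and put
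$$\|f\|_{k,\beta}:=\sup_{\rho>0}\;\rho^{-\beta}\,
\|f(\rho\,\cdot)\|_{C^{k,1/2}(\cC\cap\{1\le r\le2\})}.$$

{\bf THEOREM (Maz'ya--Plamenevskii [MP]).} {\em If $\beta(\beta+1)$ is not
an eigenvalue of minus the Laplacian of the surface, then $\Delta_\cC$ is an
isomorphism from $\{\|f\|_{k+2,\beta}<\infty\}$ onto
$\{\|g\|_{k,\beta-2}<\infty\}$.}

\medskip
We write $f=O_k(r^m)$ if $|\nabla^jf|\le C_jr^{m-j}$ for all $j\le k$ and
small $r$. Throughout, $\chi$ is an even smooth function supported in
$(-2,2)$ and equal to $1$ on $[-1,1]$.

\section{Some Special Lagrangian Cones in $\C^6$}

Consider the orthonormal vectors
$$a=\frac{e_0+\sqrt8\,e_1}3,\qquad b=\frac{\sqrt8\,e_0-e_1}3 .$$
The stabilizer $H\subset G$ of $a$ fixes $b$ and acts on the plane of
$e_2,e_{12}$ as the full orthogonal group. Let $\cC$ be the $H$-invariant
cone formed by the points
$$c(r,\sigma,\phi)=r\left(\sqrt{\tfrac23}\,e^{i\sigma}
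(\cos\phi\;e_2+\sin\phi\;e_{12})+\sqrt{\tfrac13}\,e^{-2i\sigma}b\right),
\qquad r>0,$$
where $(\sigma,\phi)$ is taken modulo $(\pi,\pi)$ and $(0,2\pi)$. In
suitable unitary coordinates this point is
$r(e^{i(\sigma+\phi)},e^{i(\sigma-\phi)},e^{-2i\sigma})/\sqrt3$, so $\cC$ is
the torus cone of [HL1]. The conjugation acts on $\cC$ by
$\sigma\mapsto-\sigma$, and the real points are those with $\sin\sigma=0$.

The metric of $\cC$ is $dr^2+r^2(2\,d\sigma^2+\frac23d\phi^2)$. The
eigenvalues of its link are the numbers $(j^2+3l^2)/2$ with $j\equiv l$
modulo $2$, that is, $0,2,6,8,14,\dots$. We fix
$$\gamma=\frac{\sqrt{33}-1}2=2.37\ldots,\qquad\beta=\frac52 .$$
Then $r^\gamma\sin4\sigma$ is harmonic on $\cC$, the theorem of Section 2
applies to $\beta$, and $\gamma<\beta<2\gamma-2<3$.

For small $r_0$ put $M_0=\R_+\times(G\times_H(\cC\cap\{r<r_0\}))$ and
$$\iota_0(t,g,c)=t\;g\cdot(a+c).$$
We regard $r=|c|$ as a function on $M_0$. Admissible functions and
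equivariant maps on $M_0$ are determined by their restrictions to the slice
$\{t=1,\,g=1\}\subset\cC$. The norms and the symbols $O_k$ refer to these
restrictions.

Up to $G$ and dilations every point of $M_0$ is of the form $c(r,\sigma,0)$
with $0\le\sigma\le\pi$; we call it the point $(r,\sigma)$. It is fixed by
the diagonal subgroup of $G$, so every equivariant map sends it to a
diagonal matrix. Note also that the tangent space to the $G$-orbit of
$z=\diag(z_1,z_2,z_3)$ is spanned by the vectors $(z_j-z_k)e_{jk}$.

\medskip
{\bf Lemma 3.1.} {\em $\iota_0$ is a symmetric cone, and
$\Theta(\iota_0)=O_\infty(r)$.}

\smallskip
{\em Proof.} At the point $(r,\sigma)$ we have $\iota_0=a+Z_2e_2+wb$, where
$Z_2=\sqrt{2/3}\,re^{i\sigma}$ and $w=\sqrt{1/3}\,re^{-2i\sigma}$. The
surface $(Z_2,w)$ is Lagrangian in $\C^2$. The tangent space of $\iota_0$ is
the sum of its tangent plane, of $\R a$, and of the three lines
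$\R(z_j-z_k)e_{jk}$. So it is Lagrangian. The product of the differences
$z_j-z_k$ is a real multiple of $Z_2(3Z_1^2-Z_2^2)$, where
$Z_1=(\sqrt8-w)/3$, and the form $Z_2\,dZ_2\wedge dw$ is purely imaginary.
Hence $\Theta(\iota_0)=\arg(3Z_1^2-Z_2^2)=O_\infty(r)$. \eop

\medskip
We say that a symmetric cone $\iota:M\to\C^6$ {\em has an edge} if $M$
contains $M_0$ for some $r_0$, and $\iota-\iota_0=O_\infty(r^{\gamma-1})$.

\medskip
{\bf Lemma 3.2.} {\em Let $\iota$ have an edge. The following holds for all
small $\rho>0$.

\smallskip
$1).$ There is a linear operator $R$ from admissible functions of degree $0$
to those of degree $2$ such that $Rg$ is supported in $\{r\le5\rho\}$,
$$\|Rg\|_{4,\beta}\le C\|g\|_{2,\beta-2},\qquad
\Delta Rg=g\quad\hbox{on }\{r<4\rho\}.$$

$2).$ If $f,f'$ are admissible of degree $2$ and
$\|f\|_{4,\beta},\|f'\|_{4,\beta}\le1$, then on $\{r\le2\rho\}$
$$\|Q(f)-Q(f')\|_{2,\beta-2}\le C\rho^{\beta-2}
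\left(\|f\|_{4,\beta}+\|f'\|_{4,\beta}\right)\|f-f'\|_{4,\beta}.$$}

{\em Proof.} Near the part of the slice where $r$ is comparable to a small
number $\mu$ we use the coordinates $t=1+\mu t'$, $g=\exp(\mu g')$,
$c=\mu c'$, where $g'$ is orthogonal to the Lie algebra of $H$. The map
$(\iota-a)/\mu$ differs from $t'a+[g',a]+c'$ by $O(\mu^{\gamma-2})$ in every
$C^k$. The latter map parametrizes the orthogonal product $\R^3\times\cC$,
where $\R^3$ is spanned by $a,e_{13},e_{23}$. An admissible function of
degree $2$ rescales to $(1+\mu t')^2\mu^{-2}f(\mu c')$, which has
$C^{4,1/2}$ norm at most $C\mu^{\beta-2}\|f\|_{4,\beta}$. Since (\ref{lin})
is invariant under this rescaling, $2)$ follows from Lemma 2.1.

The same comparison shows that on $\{r\le5\rho\}$
$$\|(\Delta-\Delta_\cC)f\|_{2,\beta-2}\le C\rho^{\gamma-2}\|f\|_{4,\beta}.$$
Let $\chi_1$ be a cut-off function of $r/\rho$, equal to $1$ for $r\le4\rho$
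and to $0$ for $r\ge5\rho$. The operator $\Delta_\cC$ commutes with $H$ and
$\tau$, so it is an isomorphism also between the subspaces of $H$-invariant
odd functions. For small $\rho$ the same is true of
$\Delta'=\Delta_\cC+\chi_1(\Delta-\Delta_\cC)$. We take
$Rg=\chi_1(\Delta')^{-1}(\chi_1g)$. \eop

\medskip
We first solve the equation near the edge.

\medskip
{\bf Lemma 3.3.} {\em For small $r_0$ there is a special symmetric cone
$\iota_1:M_0\to\C^6$ with an edge such that, at the point $(r,\sigma)$ and
up to errors $O_\infty(r^{\beta-1})$,
\begin{equation}\label{exp}
\begin{aligned}
Z_2&=\sqrt{\tfrac23}\,re^{i\sigma}
\left(1+r^{\gamma-2}(2\cos4\sigma-i\gamma\sin4\sigma)\right),\\
Z_1&=(\sqrt8-w)/3,\qquad\zeta=(1+\sqrt8\,w)/3,\qquad\hbox{where}\\
w&=\sqrt{\tfrac13}\,re^{-2i\sigma}
\left(1-r^{\gamma-2}(4\cos4\sigma+i\gamma\sin4\sigma)\right).
\end{aligned}
\end{equation}}

{\em Proof.} Let $f_*$ be the admissible function of degree $2$ equal to
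$-r^\gamma\sin4\sigma$ on the slice, and let $\iota_*=\iota_0[f_*]$. Then
$\iota_*=\iota_0+i\nabla_\cC f_*+O_\infty(r^{2\gamma-3})$. Adding
$i\nabla_\cC f$ multiplies the components $Z_2$ and $w$ of $\iota_0$ by
$$1+\frac{if_r}r-\frac{f_\sigma}{2r^2}\qquad\hbox{and}\qquad
1+\frac{if_r}r+\frac{f_\sigma}{r^2}$$
respectively. So $\iota_*$ has an edge and satisfies (\ref{exp}). Since
$\Delta_\cC f_*=0$, Lemma 3.1 and the rescaling used in Lemma 3.2 give
$\Theta(\iota_*)=O_\infty(r^{2\gamma-4})$.

Take $R$ and $Q$ for $\iota_*$. For $\mu\ll\rho$ consider the map
$$g\longmapsto-\chi(r/\mu)\left(\Theta(\iota_*)+Q(Rg)\right)$$
on a fixed small ball of the norm $\|\cdot\|_{2,\beta-2}$. Its value at $0$
has norm $O(\mu^{2\gamma-2-\beta})$, and its Lipschitz constant is
$O(\mu^{\beta-2})$. For small $\mu$ it has a fixed point $g$. By
(\ref{lin}), $\iota_1=\iota_*[Rg]$ is special on $\{r<\mu\}$. Interior
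Schauder estimates for the rescaled equation give $Rg=O_\infty(r^\beta)$, so
(\ref{exp}) holds for $\iota_1$. \eop

\medskip
Let us draw a consequence of (\ref{exp}), assuming only that the errors are
$O_3(r^{\beta-1})$. In the notation (\ref{coord}) put
$$\varrho=X_2/y,\qquad\Phi=X_1/X_2,\qquad\kappa=\sqrt2/3 .$$
The imaginary parts of the errors vanish where $\sin\sigma=0$, so they can
be divided by $\sin\sigma$ with the loss of one derivative. We get
\begin{equation}\label{phi}
\begin{aligned}
\varrho&=\sqrt6\,r\sin\sigma\,\left(1+O_1(r^{\gamma-2})\right),\\
\Phi&=\kappa\cos\sigma+r^{\gamma-2}\psi(\sigma)+O_1(r^{\beta-2}),
\end{aligned}
\end{equation}
with a smooth function $\psi$. At $\sigma=0$ the quotients
$X_1/(r\sin\sigma)$ and $X_2/(r\sin\sigma)$ are, up to $O(r^{\beta-2})$,
$$\frac2{3\sqrt3}\left(1+(2\gamma-4)r^{\gamma-2}\right)\quad\hbox{and}\quad
\sqrt{\frac23}\left(1+(2-4\gamma)r^{\gamma-2}\right).$$
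The two inequalities on which the construction rests are therefore
\begin{equation}\label{signs}
\psi(0)=6\kappa(\gamma-1)>0,\qquad\kappa<1/\sqrt3 .
\end{equation}
The second one is used as follows: for $|\Phi|\le1/\sqrt3$ the matrix
$\Phi e_1+e_2$ has a multiple eigenvalue only if $|\Phi|=1/\sqrt3$, and it
is degenerate only if $\Phi=0$. Composing $\tau$ with an element of $H$
which reverses $e_2$, we also find
\begin{equation}\label{odd}
\Phi(r,\pi-\sigma)=-\Phi(r,\sigma).
\end{equation}

Next we close up the set of real points of $\iota_1$. For $K\subset V$ put
$\hat K=\{y(p+e_0):\;p\in K,\ y>0\}$.

\medskip
{\bf Lemma 3.4.} {\em There is a smooth $G$-invariant hypersurface
$K\subset V$ with an equivariant unit normal $N$ such that:

\smallskip
$1).$ outside a compact subset of $K$, the cone $\hat K$ coincides with the
set of real points of $\iota_1$ at which $r$ is small;

\smallskip
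$2).$ $N:K\to S^4$ is an immersion, and the matrix $N(p)$ is non-degenerate
for every $p\in K$;

\smallskip
$3).$ $K$ contains a positive multiple of $\nu:=\diag(1,-2,1)/\sqrt6$.}

\smallskip
{\em Proof.} The real points $(r,0)$ give the plane curve
$$p(r)=P/y=\sqrt8\,e_1+r(-3\sqrt3\,e_1+\sqrt6\,e_2)+O_\infty(r^{\gamma-1}).$$
At these points $\partial_\sigma\iota_1$ is purely imaginary. By the
Lagrangian condition its imaginary part is orthogonal to the real tangent
vector $p'(r)$. So $\Phi(r,0)e_1+e_2$ is normal to the curve.

We use the orthonormal basis $\nu=(e_1+\sqrt3e_2)/2$,
$\nu'=(\sqrt3e_1-e_2)/2$. In it the curve is a graph $\ell\nu'+k(\ell)\nu$
over an interval with right end $\ell_*=\sqrt6$. Here
$k(\ell_*)=\ell_*/\sqrt3$ and $d\ell/dr<0$. Its normal is
$\nu-k'(\ell)\nu'$, whence
\begin{equation}\label{slope}
\Phi(r,0)=\frac{1-\sqrt3\,k'}{\sqrt3+k'} .
\end{equation}
The right side has negative derivative with respect to $k'$. By (\ref{phi})
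and (\ref{signs}), the left side tends to $\kappa\in(0,1/\sqrt3)$ as
$r\to0$, and it has positive derivative for small $r$. Hence
$0<k'(\ell_*)<1/\sqrt3$, and $k''>0$ near $\ell_*$.

We can therefore extend the germ of $k'$ at $\ell_*$ to a smooth odd
function on $(-\ell_*,\ell_*)$ with positive derivative. Then $k$ extends to
an even function with $k''>0$. It lies above its tangent at $\ell_*$, so
$k(\ell)>|\ell|/\sqrt3$. Thus the part $0<\ell<\ell_*$ of the graph lies in
the open sector between $e_1$ and $\nu$, which consists of pairwise
non-conjugate matrices with simple eigenvalues. Let $K$ be the $G$-orbit of
the graph. Near $k(0)\nu$ it meets the normal space to the orbit of this
point in the surface of revolution of the even function $k$. So $K$ is a
smooth hypersurface, and $1)$ and $3)$ hold.

For $0\le\ell<\ell_*$ the normal $N$ is a positive multiple of
$\Phi e_1+e_2$, where $\Phi$ is the right side of (\ref{slope}). We have
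$\kappa<\Phi\le1/\sqrt3$, with equality only at $\ell=0$. So $N$ is a
non-degenerate matrix. By equivariance, $dN$ sends $(p_j-p_k)e_{jk}$ to
$(N_j-N_k)e_{jk}$, where $p_j,N_j$ are the diagonal entries. For $\ell>0$
this gives three non-zero principal curvatures, and the fourth one is
non-zero because $k''>0$. For $\ell=0$ it gives two, and the other two have
absolute value $k''(0)$. \eop

\medskip
{\bf Lemma 3.5.} {\em There is a smooth symmetric cone $\iota_2:M\to\C^6$
which equals $\iota_1$ on $M_0$ for some $r_0$, whose set of $\tau$-fixed
points is $\hat K$, and whose angle vanishes to order $15$ along $\hat K$.}

\smallskip
{\em Proof.} Let $\hat N$ be the unit normal of $\hat K\subset E$. The
conormal bundle $\jmath(z,s)=z+is|z|\hat N(z)$, $z\in\hat K$, is a symmetric
cone, and its angle vanishes at $s=0$. At a real point the tangent space of
$\iota_1$ is Lagrangian and $\tau$-invariant, with real part $T\hat K$. So
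it is the tangent space of $\jmath$.

Fix a small $\mu$. Near $\hat K\cap\{\mu<r<4\mu\}$ we can then parametrize
$\iota_1$ as $\jmath+i\xi$ with $\xi=O(s^2)$. The closed form of Lemma 2.1
has a unique primitive $f$ vanishing on $\hat K$. It is admissible, and
$f=O(s^3)$. Multiply $f$ by an invariant function on $\hat K$ equal to $1$
for $r\le2\mu$ and to $0$ outside $\{r<3\mu\}$. The resulting graph joins
$\iota_1$ to $\jmath$. We obtain a symmetric cone, defined on the union of
$\{r<\mu\}$ with a thin neighbourhood of $\hat K$, which is special for
small $r$.

From now on $s$ denotes the signed distance to $\hat K$ in the link of the
cone, extended with degree $0$. Since the angle is odd, it has the form
$s^jh+O(s^{j+2})$, where $j$ is odd and $h$ is an invariant function on
$\hat K$ vanishing for $r<2\mu$. Deform the cone by
$$f=-|z|^2\,\frac{s^{j+2}h}{(j+1)(j+2)} .$$
This does not move $\hat K$. By (\ref{lin}) the new angle is $O(s^{j+1})$,
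hence $O(s^{j+2})$ because it is odd. We repeat this until $j=15$, shrinking
the neighbourhood of $\hat K$ at each step. \eop

\medskip
We extend $r$ to a smooth function on $M$, invariant under $G$, $\tau$ and
dilations, with $r\ge r_0$ outside $M_0$. Away from the edge we complete the
norms $\|\cdot\|_{k,\beta}$ by the usual $C^{k,1/2}$ norms on the link
$\Lambda=\{|\iota_2|=1\}$. Let $s$ be the signed distance for $\iota_2$. The
next proposition provides the cone from which the solution will be obtained.

\medskip
{\bf Proposition 3.1.} {\em There is $\rho>0$ such that for every small
$\delta>0$ one can find an admissible function $f_\delta$ of degree $2$ on
$M$, with $\|f_\delta\|_{4,\beta}\le\delta$, for which $\iota_2[f_\delta]$
is special on $\{r<\rho/2\}\cup\{|s|<\delta/2\}$.}

\smallskip
{\em Proof.} Fix $\rho<r_0/6$ and $R$ as in Lemma 3.2. All functions below
are supported in a fixed set $\{r\le5\rho\}\cup\{|s|\le\delta_0\}$, and the
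constants do not depend on $\delta$. We write $\|g\|$ for
$\|g\|_{2,\beta-2}$. On functions of degree $2$ the Laplacian acts as
$\Delta_\Lambda+12$.

We first construct an approximate right inverse. For an admissible $g$ of
degree $0$ put $h=g-\Delta Rg$. This function vanishes for $r<4\rho$.
Consider the problem
$$(\Delta_\Lambda+12)v=h\quad\hbox{in }\;
S_\delta=\Lambda\cap\{r>\rho/2,\ |s|<3\delta\},\qquad
v=0\quad\hbox{on }\partial S_\delta .$$
Let $\varphi\ge0$ be a smooth function of $r$ equal to $1$ for $r\le3\rho$
and to $0$ for $r\ge4\rho$. The function
$v_0=e^{-c_0\varphi/\delta}\cos(s/4\delta)$ is positive on
$\overline{S_\delta}$. For a small fixed $c_0>0$ and all small $\delta$,
$$(\Delta_\Lambda+12)v_0=\frac{e^{-c_0\varphi/\delta}}{\delta^2}
\left(-\frac{\cos(s/4\delta)}{16}+O(c_0)+O(\delta)\right)
\le-\frac{e^{-c_0\varphi/\delta}}{32\,\delta^2}.$$
So the maximum principle holds in the Lipschitz domain $S_\delta$. The
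problem has a unique solution $v$, which is admissible by uniqueness. Since
$\varphi=0$ on the support of $h$, we have $|v|\le32\delta^2\sup|h|\;v_0$.
Thus $|v|\le C\delta^2\|g\|$ everywhere, and $|v|\le Ce^{-c_0/\delta}\|g\|$
for $r\le3\rho$. Put
$$R_\delta g=Rg+(1-\chi(r/\rho))\,\chi(s/\delta)\,v .$$
Interior Schauder estimates [GT] on balls of radius $\delta$ give
$$\|R_\delta g\|_{4,\beta}\le C\delta^{-3}\|g\| .$$
On $\{r<\rho\}$ we have $\Delta R_\delta g=g$. On $\{r\ge\rho,\ |s|<\delta\}$
we have $\Delta R_\delta g-g=-[\Delta,\chi(r/\rho)]v$. This term is
supported in $\{\rho\le r\le2\rho\}$, and by the same estimates its norm is
at most $C\delta^{-5}e^{-c_0/\delta}\|g\|$.

Now let $\eta=\chi(2r/\rho)+(1-\chi(2r/\rho))\chi(2s/\delta)$. This function
equals $1$ on the set in the statement, and it is supported in
$\{r<\rho\}\cup\{|s|<\delta\}$. Multiplication by $\eta$ has norm at most
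$C\delta^{-3}$. Consider
$$Tg=-\eta\left(\Theta(\iota_2)+(\Delta R_\delta g-g)+Q(R_\delta g)\right)$$
on the ball $\|g\|\le\delta^{10}$. There
$\|R_\delta g\|_{4,\beta}\le C\delta^7$. Lemma 3.5 gives
$\|T0\|\le C\delta^{12}$. By Lemmas 2.1 and 3.2 the Lipschitz constant of
$T$ is at most
$$C\delta^{-3}\left(\delta^{-5}e^{-c_0/\delta}
+\delta^7\cdot\delta^{-3}\right)\le C\delta .$$
So $T$ has a fixed point $g$. Where $\eta=1$, the equation $g=Tg$ says that
$\Theta(\iota_2)+\Delta R_\delta g+Q(R_\delta g)=0$. We take
$f_\delta=R_\delta g$. \eop

\section{Passage to the Potential}

Let $\iota=\iota_2[f_\delta]$. We have to show that near its real points
this cone is a graph over the variables $(X,y)$. The immersion $\iota$
satisfies (\ref{exp}) with errors $O_3(r^{\beta-1})$, so (\ref{phi}) holds
for it, uniformly in $\delta$. Away from the edge $\iota$ tends to $\iota_2$
in $C^3$ as $\delta\to0$. We keep the notation $\hat K$ for the set of
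$\tau$-fixed points of $M$. Consider on the link the equivariant map
$$\Pi=X/y .$$

{\bf Lemma 4.1.} {\em One can choose $r_1<\rho/2$, $\delta$ and
$\varepsilon>0$ with the following property. Let
$D=\Lambda\cap(\{r<r_1\}\cup\{|s|<\delta/2\})$. Then $\Pi$ vanishes in
$\overline D$ only on $\hat K$, we have $|\Pi|\ge\varepsilon$ on
$\partial D$, and
$$\Pi:\;U=D\cap\{0<|\Pi|<\varepsilon\}\longrightarrow
\{X\in V:\;0<|X|<\varepsilon\}$$
is a diffeomorphism with $|(d\Pi)^{-1}|\le C/|\Pi|$.}

\smallskip
{\em Proof.} We begin near the edge, at a point $(r,\sigma)$ with
$0<\sigma<\pi$. There $\Pi=\varrho\,(\Phi e_1+e_2)$ and $\varrho>0$. By
(\ref{odd}), $\psi(\sigma)\cos\sigma=\psi(0)+O(\sin\sigma)$. So (\ref{phi})
gives
$$\frac{\varrho_\sigma\Phi_r-\varrho_r\Phi_\sigma}{\sqrt6}
=\kappa\sin^2\sigma+(\gamma-2)\psi(0)\,r^{\gamma-2}
+O(r^{\gamma-2}\sin\sigma)+o(r^{\gamma-2}).$$
The third term is at most $\frac\kappa2\sin^2\sigma+Cr^{2\gamma-4}$ in
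absolute value. By (\ref{signs}) there are $r_1,c_1>0$, independent of
$\delta$, such that
$$\varrho_\sigma\Phi_r-\varrho_r\Phi_\sigma\ge c_1r^{\gamma-2},\qquad
|\Phi|\le1/\sqrt3-c_1\qquad\hbox{for }r\le r_1 .$$
In the induced metric the map $(r,\sigma)\mapsto(\varrho\Phi,\varrho)$ has a
bounded differential, and its Jacobian is at least
$\varrho r^{\gamma-3}/C\ge\varrho/C$. In the three remaining directions
$d\Pi$ sends $(z_j-z_k)e_{jk}$ to $\im(z_j-z_k)e_{jk}/y$, and
$|\im(z_j-z_k)|\ge\varrho/C$ by the bound on $\Phi$. This proves
$|(d\Pi)^{-1}|\le C/|\Pi|$ for $r\le r_1$.

For small $\delta$ the rest of $\overline D$ has coordinates $(p,s)$, where
$p$ lies in a fixed compact subset of $K$. Since $\Pi$ is odd, we can write
$\Pi=s\,Y(p,s)$ with $Y\in C^2$. For the cone $\iota_2$ the vector $Y(p,0)$
is a non-zero multiple of $N(p)$. By Lemma 3.4 the five vectors
$Y,\partial_pY$ are then linearly independent, and the matrix $Y$ is
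non-degenerate. Both properties persist, with uniform bounds, for $\iota$
and $|s|\le\delta/2$ if $\delta$ is small. We fix such a $\delta$. Since
$d\Pi=(s\,\partial_pY,\;Y+s\,\partial_sY)$, we get again
$|(d\Pi)^{-1}|\le C/|\Pi|$. We also see that $\det X\ne0$ on this part for
$s\ne0$.

Thus $\Pi$ vanishes only on $\hat K$. The boundary $\partial D$ is compact
and disjoint from $\hat K$, so $|\Pi|\ge\varepsilon$ on it for some
$\varepsilon>0$. Also $\Pi\to0$ as $r\to0$. Hence $\Pi$ is a proper local
diffeomorphism from $U$ to the punctured ball, that is, a covering. The
punctured ball is simply connected, so it remains to prove that $U$ is
connected.

Every component of $U$ contains a point where $\det X=0$. Such a point has
$r\le r_1$, and it is conjugate to a point $(r,\sigma)$ with $\Phi=0$. If
$r_1$ was chosen small enough, (\ref{phi}) and (\ref{odd}) force
$\sigma=\pi/2$, and $|\Pi|=\varrho(r,\pi/2)$ is increasing in $r$. So
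$U\cap\{\det X=0\}$ is the $G$-orbit of one interval. It is connected, and
therefore so is $U$. \eop

\medskip
We are ready for the main result.

\medskip
{\bf Theorem 4.1.} {\em Let $n=6$ and $\theta=0$, or let $n\ge7$ and
$|\theta|<(n-6)\pi/2$. There exist a ball $B\subset\R^n$, an affine subspace
$\Sigma$ of codimension five through its center, and a Lipschitz viscosity
solution $u$ of $\F(D^2u)=\theta$ in $B$ such that:

\smallskip
$(i)$ $u$ is analytic in $B\setminus\Sigma$ and
$|D^2u|\le C/{\rm dist}(\cdot,\Sigma)$; in particular $u\in W^{2,p}(B)$ for
all $p<5$;

\smallskip
$(ii)$ $u$ is not differentiable at any point of $\Sigma\cap B$, and no
$C^1$ function touches $u$ from above or from below at such a point;

\smallskip
$(iii)$ the graph of $Du$ over $B\setminus\Sigma$ has finite area and, as a
current, has no boundary in $B\times\R^n$; it is calibrated by
$\re(e^{-i\theta}dz_1\wedge\dots\wedge dz_n)$ and hence area-minimizing;

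\smallskip
$(iv)$ if $\theta'>\theta-\pi/2$, then in no ball centered on $\Sigma$ is
$u$ a uniform limit of $C^2$ functions $w$ with $\F(D^2w)\ge\theta'$.}

\medskip
{\em Proof.} Let first $n=6$. By Lemma 4.1 the cone $\iota(\R_+U)$ is the
graph of a map $(P,q)$ over the set $\{0<|X|<\varepsilon y\}$. This map is
homogeneous of degree one, and its differential is symmetric because the
cone is Lagrangian. By Euler's identity it is the gradient of
$$u(X,y):=\tfrac12\left(\langle X,P\rangle+yq\right).$$
The function $u$ is $G$-invariant, and the symmetry $\tau$ gives
$u(-X,y)=-u(X,y)$. By Proposition 3.1 and (\ref{omega}),
$\F(D^2u)\in\pi\Z$. The domain is connected, so $\F(D^2u)$ is constant. It
changes sign under $X\mapsto-X$, and hence
$$\F(D^2u)=0 .$$
By elliptic regularity $u$ is analytic for $X\ne0$.

\smallskip
$(i)$. We have $|Du|\le Cy$. The function $q$ is odd under $\tau$, so it is
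$O(r|\sin\sigma|)$ near the edge and $O(|s|)$ on the rest of $D$. Hence
$|q|\le C|X|$ and $|u|\le Cy|X|$. So $u$ extends by zero to
$\Sigma=\{X=0\}$ as a locally Lipschitz function. Lemma 4.1 gives
$|D^2u|\le Cy/|X|$. Let $B$ be a small ball centered at the point $X=0$,
$y=1$. Since $\Sigma$ has codimension five, $u\in W^{2,p}(B)$ for $p<5$.

\smallskip
$(ii)$. By Lemma 3.4, $K$ contains the point $p=k(0)\nu$ with $k(0)>0$. The
curve $s\mapsto(p,s)$ in $D$ is fixed by the stabilizer of $\nu$, so along
it $X$ and $P$ are multiples of $\nu$. If $\delta$ was chosen small enough,
$P/y$ is close to $k(0)\nu$ there. Integrating, we find $m>0$ such that, in
$B$,
\begin{equation}\label{ray}
u(tX,y)\ge mt,\qquad u(-tX,y)\le-mt\qquad
\hbox{for }X\in{\mathcal V}:=G\cdot\nu,\ \ t\ge0 .
\end{equation}
If $u$ is differentiable at $(0,y)$, or is touched there from above by a
$C^1$ function, then some linear function is at least $m$ on ${\mathcal V}$.
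This is impossible, because the mean value of $X$ over ${\mathcal V}$ is
zero. Touching from below is excluded since $u$ is odd. In particular the
viscosity conditions are empty on $\Sigma$, and $u$ is a viscosity solution
in all of $B$.

\smallskip
$(iii)$. Let $M'$ be the cone over $D\cap\{|\Pi|<\varepsilon\}$. It is a
manifold containing $\hat K$, and $\iota$ is special on it, so $\im\Omega$
orients it. On the graph $\det(I+iD^2u)>0$, since $\F(D^2u)=0$. By
(\ref{omega}) this orientation is therefore the orientation of the graph.
The set $\hat K$ has measure zero in $M'$, so the graph and $\iota(M')$
define the same current.

The immersion of $M'$ into $\{|X|<\varepsilon y\}\times\R^6$ is proper away
from the edge. So the current vanishes on $d((1-\chi(r/\mu))\alpha)$ for
every compactly supported $5$-form $\alpha$ and every small $\mu$. On
bounded sets the part $\{r<2\mu\}$ has area $O(\mu^3)$, and the gradient of
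the cut-off is $O(1/\mu)$ on the support of $\alpha$. Letting $\mu\to0$, we
see that the current has locally finite mass and no boundary. It is
calibrated, as recalled in Section 2.

\smallskip
For $n\ge7$ we add to $u$ the function $\lambda|x''|^2/2$, where
$x''\in\R^{n-6}$ and $(n-6)\arctan\lambda=\theta$. The gradient graph is
multiplied by a Lagrangian plane, and $(i)$--$(iii)$ follow in the same way.

\smallskip
$(iv)$. Let $B'\subset B$ be an open ball centered on $\Sigma$. Denote by
$x'\in\R^{n-5}$ the coordinates $(y,x'')$ measured from its center. For
large $L$ put
$$\Psi=-L|X|^2+\lambda|x''|^2/2+|x'|^2/L ,$$
where the middle term is absent if $n=6$. Suppose that $D^2(w-\Psi)$ has at
most two positive eigenvalues at some point. Then
$\lambda_j(D^2w)\le\lambda_{j+2}(D^2\Psi)$ for $j\le n-2$, so at this point
$$\F(D^2w)\le\pi-3\arctan2L+\arctan\frac2L
+(n-6)\arctan\left(\lambda+\frac2L\right).$$
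The right side tends to $\theta-\pi/2$ as $L\to\infty$. We fix $L$ for which
it is less than $\theta'$. Then $\F(D^2w)\ge\theta'$ implies that
$D^2(w-\Psi)$ has at least three positive eigenvalues everywhere.

For small $t_0,t_1>0$ consider the subsets of $B'$
$$S_+=\{x'=0,\ X\in[0,\infty)\,{\mathcal V}\},$$
$$S_-=\{X\in-t\,t_0{\mathcal V},\ |x'|=(1-t)t_1\ \hbox{ for some }
t\in[0,1]\}.$$
By (\ref{ray}), $u-\Psi\ge0$ on $S_+$. If $t_0<m/L$, then $u-\Psi\le-5c_2$
on $S_-$ for some $c_2>0$. The Veronese surface ${\mathcal V}$ is a real
projective plane, and $S_-$ is its join with the sphere $S^{n-6}$. Hence
$H_{n-3}(S_-;\Z_2)\ne0$.

The quotient $S^4/G$ is an interval whose ends are the orbits
$\pm{\mathcal V}$. Moving the eigenvalues along this interval, we obtain a
deformation retraction of $S^4\setminus{\mathcal V}$ onto $-{\mathcal V}$.
Cover $B'\setminus S_+$ by the two sets
$\{X\notin[0,\infty){\mathcal V}\}$ and $\{x'\ne0\}$. These sets and their
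intersection have the homotopy types of ${\mathcal V}$, $S^{n-6}$ and
${\mathcal V}\times S^{n-6}$, and in each case the inclusion of the
corresponding part of $S_-$ is a homotopy equivalence. By the
Mayer--Vietoris sequence, the inclusion $S_-\subset B'\setminus S_+$ induces
an isomorphism in homology.

Suppose now that $|w-u|<c_2$ and $\F(D^2w)\ge\theta'$ in $B'$. Add to
$w-\Psi$ a smooth non-negative convex function which vanishes on $S_-$ and
tends to $+\infty$ at $\partial B'$. Approximate the sum within $c_2$, in
the fine $C^2$ topology, by a smooth Morse function $W$ whose Hessian still
has at least three positive eigenvalues. Then $W<-3c_2$ on $S_-$ and
$W>-2c_2$ on $S_+$. Let $B''$ be the sublevel set of $W$ at a regular value
between these two numbers, so that
$$S_-\subset B''\subset B'\setminus S_+ .$$
Then $H_{n-3}(B'';\Z_2)\ne0$. On the other hand, $W$ is an exhaustion of
$B'$ whose critical points have index at most $n-3$. By Morse theory [M],
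$H_{n-2}(B',B'';\Z_2)=0$. Since $B'$ is contractible, it follows that
$H_{n-3}(B'';\Z_2)=0$. This contradiction proves $(iv)$. \eop

\medskip
{\em Remark 4.1.} For $n=6$ the closure of the gradient graph is an immersed
analytic submanifold outside the three-dimensional cone $\R_+G\cdot a$ over
a Veronese surface. Along that cone its tangent cone is $\R^3\times\cC$. The
gradient is discontinuous because the projection to $\R^6$ collapses the
five-dimensional set $\iota(\hat K)$ to a half-line.

\medskip
{\em Remark 4.2.} If $a$ makes the angle $\vartheta$ with $e_0$, the number
$\kappa$ in (\ref{phi}) is $\sqrt2\cos\vartheta$. Without the variable $y$
one would have $\kappa=\sqrt2$, and the second inequality in (\ref{signs})
would fail. This is why the construction needs six variables and not five.

\bigskip\bigskip
\centerline{\bf REFERENCES}
\bigskip

\noindent [BOS] A. Bhattacharya, G. Orriols, A. Skorobogatova; {\it Sharp
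partial regularity of Hamiltonian stationary and special Lagrangian graphs},
arXiv:2608.27324.

\medskip\noindent [CHS] L. Caffarelli, R. Hardt, L. Simon; {\it Minimal
surfaces with isolated singularities}, Manuscripta Math. 48 (1984), 1--18.

\medskip\noindent [DF] K. Diederich, J. E. Forn\ae ss; {\it Smoothing
$q$-convex functions and vanishing theorems}, Invent. Math. 82 (1985),
291--305.

\medskip\noindent [DG] B. Dimler, F. Gaia; {\it Special Lagrangians with
multiple isolated singularities}, arXiv:2607.26302.

\medskip\noindent [F] Z. Fan; {\it Geometric regularity for semi-convex
viscosity solutions to the special Lagrangian equation}, arXiv:2609.07458.

\medskip\noindent [GT] D. Gilbarg, N. Trudinger; {\it Elliptic Partial
Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\medskip\noindent [HL1] R. Harvey, H. B. Lawson Jr.; {\it Calibrated
geometries}, Acta Math. 148 (1982), 47--157.

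\medskip\noindent [HL2] F. R. Harvey, H. B. Lawson Jr.; {\it Dirichlet
duality and the nonlinear Dirichlet problem}, Comm. Pure Appl. Math. 62
(2009), 396--443.

\medskip\noindent [J] D. Joyce; {\it Special Lagrangian submanifolds with
isolated conical singularities. V. Survey and applications}, J. Differential
Geom. 63 (2003), 279--347.

\medskip\noindent [M] J. Milnor; {\it Morse Theory}, Princeton University
Press, 1963.

\medskip\noindent [MP] V. G. Maz'ya, B. A. Plamenevskii; {\it Estimates in
$L_p$ and in H\"older classes and the Miranda--Agmon maximum principle for
solutions of elliptic boundary value problems in domains with singular
points on the boundary}, Math. Nachr. 81 (1978), 25--82.

\medskip\noindent [MS] C. Mooney, O. Savin; {\it Non-$C^1$ solutions to the
special Lagrangian equation}, Duke Math. J. 173 (2024), 2929--2945.

\medskip\noindent [MSh] C. Mooney, R. Shankar; {\it Semi-convex viscosity
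solutions of the special Lagrangian equation}, arXiv:2510.17202.

\medskip\noindent [NTV] N. Nadirashvili, V. Tkachev, S. Vl\u adu\c t; {\it A
non-classical solution to a Hessian equation from Cartan isoparametric
cubic}, Adv. Math. 231 (2012), 1589--1597.

\medskip\noindent [NV] N. Nadirashvili, S. Vl\u adu\c t; {\it Singular
solution to special Lagrangian equations}, Ann. Inst. H. Poincar\'e Anal.
Non Lin\'eaire 27 (2010), 1179--1188.

\medskip\noindent [S] N. Smale; {\it Minimal hypersurfaces with many
isolated singularities}, Ann. of Math. 130 (1989), 603--642.

\medskip\noindent [WY1] D. Wang, Y. Yuan; {\it Singular solutions to special
Lagrangian equations with subcritical phases and minimal surface systems},
Amer. J. Math. 135 (2013), 1157--1177.

\medskip\noindent [WY2] D. Wang, Y. Yuan; {\it Hessian estimates for special
Lagrangian equations with critical and supercritical phases in general
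dimensions}, Amer. J. Math. 136 (2014), 481--499.

\end{document}
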